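\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{stmt}{\medskipamount}{\medskipamount}{\itshape}{}{\bfseries}{}{.6em}{\thmname{#1} (\thmnumber{#2})\thmnote{ \textnormal{(#3)}}}
\newtheoremstyle{txt}{\medskipamount}{\medskipamount}{}{}{\bfseries}{}{.6em}{\thmname{#1} (\thmnumber{#2})}
\theoremstyle{stmt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{txt}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\fd}{fd}
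\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\enspace}

\title{Self-linkage away from a line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth connected curve $C$ in $\PP^3$ is self-linked away from any other line $L$ that meets it: there are two surfaces whose intersection cycle is $2C+mL$ with $m>0$. In particular, two homogeneous equations define $C\cup L$ set-theoretically. The theorem holds over an algebraically closed field of any characteristic, and extends to curves that are locally complete intersections. In general, the line cannot be omitted, and the coefficient $2$ cannot be lowered. The main tool is an approximation theorem for $\SL_2$ along the pencil of planes through $L$.
\end{abstract}

\section{Introduction}

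The goal of this paper is Theorem (\ref{main}). For an integral curve $C\subset\PP^3$ that is locally a complete intersection, and for any other line $L$ meeting $C$, it provides two surfaces $X_1$ and $X_2$ with intersection cycle
\[
X_1\cdot X_2=2C+mL,\qquad m>0.
\]
So the surfaces have simple contact along $C$, and apart from $C$ they share only $L$. Nothing is assumed about the degree, the genus, or the liaison class of $C$, nor about the characteristic. Thus \emph{every smooth connected space curve becomes a set-theoretic complete intersection when a single line is attached to it.}

A curve satisfying the displayed equation with $m=0$ is called \emph{self-linked}. Such curves are scarce; see Rao \cite{R} and Ellia \cite{E}. Notably, in characteristic $0$, a self-linked curve with $\omega_C\simeq\cO_C(a)$ must be a complete intersection. Beorchia and Ellia \cite{BE} proved this for smooth curves, and Franco, Kleiman, and Lascu \cite[Thm.~(3.2)]{FKL} proved it for Cohen--Macaulay schemes of codimension $2$. The latter paper was our starting point. Theorem (\ref{main}) shows that all such restrictions disappear once one line is deleted from $\PP^3$.

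Self-linkage is studied as the first case of an old problem: is every irreducible curve in $\PP^3$ the set-theoretic intersection of two surfaces? (See \cite[Question~7.1]{HP2}.) Kneser \cite{K} showed that three surfaces suffice. In positive characteristic, two suffice for curves in affine $3$-space by Cowsik and Nori \cite{CN}, and for certain projective curves, such as Macaulay's rational quartic, by Hartshorne \cite{H}. Much of the work in characteristic $0$ excludes surfaces of low degree or with mild singularities; see Jaffe \cite{J}, Hartshorne and Polini \cite{HP1}, and Djaljapayan \cite{D}. We do not solve this problem. We solve it up to one line, which may be prescribed, and with the least possible multiplicity along the curve.

Two classical results come closest to ours. Cayley represented a space curve as the partial intersection of a cone and a monoid; the residual consists of concurrent lines, whose number grows with the degree of the curve. Ferrand \cite{F} and Szpiro \cite{Sz} proved that a local complete intersection curve in affine $3$-space carries a double structure that is a complete intersection. In our language, $C$ is self-linked away from a \emph{plane}; their theorem gives no control over the curve in which the two surfaces meet inside that plane. We replace the plane by a line. It cannot be replaced by a finite set, since two surfaces have no isolated common points.

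To prove Theorem (\ref{main}), we fiber $\PP^3-L$ by the planes through $L$. On the generic fiber, $C$ is defined by Cayley's cone $F=0$ and monoid $\eta=0$. The difficulty is to find equations that specialize correctly to every fiber at once. Since $C$ meets $L$, there are cones $G=0$ of arbitrarily large degree $e$, with the same vertex as $F=0$, that meet $C-L$ in only a bounded number of points. For a suitable fixed factor $\lambda$, the equations
\[
\lambda G\eta-F=0\quad\text{and}\quad GF=0
\]
then have degree about $e$, and they define $C$ on all but a bounded number of fibers. On each of those fibers there is a local remedy. It comes either from Serre's construction \cite{S}, as in the work of Ferrand and Szpiro, or from a Whitney umbrella; the umbrella accounts for the coefficient $2$. Proposition (\ref{approx}) combines the local remedies, at a cost in degree that is independent of $e$. For large $e$, enough degree is left over to repair the last fiber by Euclidean division.

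Section 2 collects the tools: three lemmas on pairs of generators, the approximation theorem, and the construction of $G$. Section 3 contains the proof of Theorem (\ref{main}), followed by two examples, which show that it is sharp. Throughout, $k$ is an algebraically closed field of arbitrary characteristic.

\section{Approximation along a pencil}

Matrices act on pairs, which are viewed as columns. If $f,g$ lie in an ideal $\fa$, then $f\wedge g$ denotes their class in $\bigwedge^2(\fa/\fa^2)$. The first two lemmas are standard.

\begin{lemma}\label{koszul}
Let $\fa$ be an ideal of a ring $A$, generated by a regular sequence of length $2$. Let $(f,g)$ and $(f',g')$ be two pairs of generators with $f\wedge g=f'\wedge g'$. Then some $M\in\SL_2(A)$ carries $(f,g)$ to $(f',g')$.
\end{lemma}

\begin{proof}
Take any matrix carrying $(f,g)$ to $(f',g')$. Since $f\wedge g$ is a basis of $\bigwedge^2(\fa/\fa^2)$ over $A/\fa$, the determinant has the form $1+af'+bg'$. Add $-b\,(g,-f)$ to the first row, and $a\,(g,-f)$ to the second. The image of $(f,g)$ is unchanged, and the determinant changes by $-bg'-af'$.
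\end{proof}

\begin{lemma}[Serre]\label{serre}
Let $A$ be a polynomial ring over a discrete valuation ring, and $\fa\subset A$ an ideal that is locally a complete intersection of height $2$. Let $\theta$ generate $\bigwedge^2(\fa/\fa^2)$. Then $\fa$ has generators $a,b$ with $a\wedge b=\theta$.
\end{lemma}

\begin{proof}
The dual of $\theta$ generates $\Ext^1_A(\fa,A)=\Hom_A(\bigwedge^2(\fa/\fa^2),A/\fa)$. So, by \cite{S}, the corresponding extension $0\to A\to P\to\fa\to0$ has $P$ projective of rank $2$. Finitely generated projective modules over a polynomial ring over a principal ideal domain are free, by the Quillen--Suslin theorem \cite{Q}. Hence the extension is the Koszul complex of a pair of generators $a,b$. Its class is, up to sign, the dual of $a\wedge b$. Change the sign of $a$ if need be.
\end{proof}

In the next lemma, $f'=0$ is a Whitney umbrella, on which $\eta$ is the square of the rational function $F/(\lambda G^2)$.

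\begin{lemma}\label{umbrella}
Let $\eta,F,\lambda,G,U,V$ be indeterminates. Set
\begin{gather*}
r:=\lambda GU+FV,\qquad A:=\mathbf Z[\eta,F,\lambda,G,U,V][1/r],\\
f:=\lambda G\eta-F,\qquad g:=GF,\qquad f':=\lambda^2G^4\eta-F^2.
\end{gather*}
Then $f,g$ generate the ideal $(\eta,F)$ of $A$. Furthermore, there are $u',h'\in A$ and $M'\in\SL_2(A)$ such that
\[
M'(f,g)=(f',u')\quad\text{and}\quad u'^2-h'f'=\eta.
\]
\end{lemma}

\begin{proof}
The first assertion follows from the identities
\[
F^2=\lambda\eta g-Ff,\qquad rF=\lambda Ug+VF^2,\qquad r\eta=U(f+F)+V\eta F.
\]
Set $s:=\lambda G^2$, so that $f'=s^2\eta-F^2$. Since $r^3\in(s,F^2)$, we may write $1=sa+F^2b$ in $A$. Set $s':=a+s\eta b$ and $u':=s'F$. Then $ss'=1+bf'$. So, modulo $f'$, we have $u'^2\equiv\eta$ and $su'\equiv F$. Thus $h'$ exists, and $f',u'$ also generate $(\eta,F)$. Finally,
\[
f'\wedge u'=s^2s'\,\eta\wedge F=s\,\eta\wedge F=f\wedge g.
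\]
Hence Lemma (\ref{koszul}) provides $M'$.
\end{proof}

\begin{setup}\label{pencil}
Fix a line $L\subset\PP^3$. The planes through $L$ are parametrized by a $\PP^1$. Call its closed points \emph{places}, and let $K$ be its function field. For a place $p$, let $\Pi_p$ be the plane, $\cO_p\subset K$ the local ring, and $\fm_p$ the maximal ideal. The projection $\PP^3-L\to\PP^1$ is affine. Let $S$ be the coordinate ring of its generic fiber, and $S_p\subset S$ that of its restriction over $\operatorname{Spec}\cO_p$. So $S_p/\fm_pS_p$ is the coordinate ring of the affine plane $\Pi_p-L$.

Choose coordinates $x_0,\dots,x_3$ with $L:x_0=x_1=0$. Set $t:=x_1/x_0$, $z:=x_2/x_0$, and $w:=x_3/x_0$. The places are then the elements $p\in k$, called \emph{finite}, and $\infty$. We have
\[
S=K[z,w],\qquad S_p=\cO_p[z,w]\ \text{ for finite }p,\qquad S_\infty=\cO_\infty[z/t,\,w/t].
\]
The intersection of the $S_p$ for finite $p$ is $R:=k[t,z,w]$.

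For nonzero $\varphi\in S$, let $\ord_p\varphi$ be the largest integer $n$ with $\varphi\in\fm_p^nS_p$. This is a valuation. Divide $\varphi$ by the $n$th power of a uniformizer, and reduce modulo $\fm_p$. The result is the \emph{initial form} $\ini_p\varphi$, a nonzero function on $\Pi_p-L$, defined up to a constant factor. Set $\deg\varphi:=-\ord_\infty\varphi$. If $\varphi\in R$, then $\deg\varphi$ is its total degree, and $\ini_\infty\varphi$ is the restriction of its homogenization to $\Pi_\infty-L$. Let $\fd\varphi$, the \emph{fiber degree}, be the degree of $\varphi$ in $z,w$.

Define the \emph{size} of $\varphi$ as the least $n$ such that $\varphi=\varphi_0/d$, where $\varphi_0\in R$ and $d\in k[t]$ have degree at most $n$. If $\varphi\ne0$ has size $n$, then $\fd\varphi\le n$ and $\sum_p|\ord_p\varphi|\le3n$. The size of a sum or of a product is at most the sum of the sizes, and an element of $K^*$ has the same size as its inverse. For a matrix, the order is the least order of an entry, whereas the size and the fiber degree are the greatest.
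\end{setup}

The proof of the next proposition combines two familiar devices: the contraction $M(sz,sw)$ of a polynomial matrix, and a substitution that makes one term dominate, as in Noether normalization.

\begin{proposition}[Approximation]\label{approx}
In the setup of \textnormal{(\ref{pencil})}, let $\Sigma$ be a finite set of places containing $\infty$, let $M_p\in\SL_2(S)$ be given for $p\in\Sigma$, and let $N>0$. Then there is an $M\in\SL_2(S)$ with the following properties.
\begin{enumerate}
\item[\textnormal{(1)}] If $p\in\Sigma$, then $\ord_p(M-M_p)\ge N$.
\item[\textnormal{(2)}] If $p\notin\Sigma$, then either $M\in\SL_2(S_p)$, or the first row of $M$, multiplied by a suitable power of $t-p$, lies in $S_p^2$ and reduces modulo $\fm_p$ to a nonzero row of constants.
\item[\textnormal{(3)}] We have $\fd M\le\sum_{p\in\Sigma}\fd M_p$, and the size of $M$ is bounded in terms of $N$, of $\#\Sigma$, and of the sizes of the $M_p$.
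\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of the quantities listed in (3).

Let $p\in\Sigma$. The constant term $M_p(0,0)\in\SL_2(K)$ is a product of at most four elementary matrices of bounded size. Let $s$ be an indeterminate, multiply their off-diagonal entries by $s$, and call the new product $E_p[s]$. Set
\[
M_p[s]:=M_p(sz,sw)\,M_p(0,0)^{-1}\,E_p[s]\in\SL_2(S[s]).
\]
Then $M_p[0]=1$ and $M_p[1]=M_p$. Given $N'$, the Chinese remainder theorem provides $s_p\in K$, of size bounded in terms of $N'$ and $\#\Sigma$, such that $\ord_p(s_p-1)\ge N'$ and $\ord_qs_p\ge N'$ for the other $q\in\Sigma$. Form the product $\widetilde M:=\prod_{p\in\Sigma}M_p[s_p]$ in any order. For a suitable bounded $N'$, it satisfies (1) and (3).

Let $\Sigma'$ be the set of places outside $\Sigma$ at which $\widetilde M$ has negative order. Their number is bounded. If there are none, take $M:=\widetilde M$. Otherwise, given $N''>0$, set
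\[
v:=\Bigl(\prod_{p\in\Sigma-\{\infty\}}(t-p)\Big/\prod_{p\in\Sigma'}(t-p)^{\#\Sigma}\Bigr)^{N''}.
\]
Then $v$ has order at least $N''$ on $\Sigma$, order at most $-N''$ on $\Sigma'$, and order $0$ elsewhere. Let $m$ be the fiber degree of the first row of $\widetilde M$. Choose $(a,b)\in k^2$ at which the homogeneous part of degree $m$ of this row does not vanish. Set
\[
M:=\widetilde M(z+av,\,w+bv)=\sum_{i\ge0}v^i\widetilde M_i.
\]
Then $M\in\SL_2(S)$. The Taylor coefficients $\widetilde M_i$ have bounded size and do not depend on $N''$, and $\widetilde M_0=\widetilde M$.

Take $N''$ large, but bounded. Then (1) and (3) hold for $M$. If $p\notin\Sigma\cup\Sigma'$, then $M\in\SL_2(S_p)$ since $v\in\cO_p$. Finally, let $p\in\Sigma'$. The first row of $M$ is $\sum_{i\le m}v^i\rho_i$, where $\rho_i$ is the first row of $\widetilde M_i$. By the choice of $(a,b)$, the row $\rho_m$ is a nonzero element of $K^2$. As $N''$ is large, the order of $v^m\rho_m$ at $p$ is strictly less than that of every other term. So (2) holds.
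\end{proof}

\begin{setup}\label{curve}
Keep the setup of (\ref{pencil}). Let $C\subset\PP^3$ be a reduced curve. Assume that $L$ meets every irreducible component of $C$, that no component lies in a plane through $L$, and that $C-L$ is locally a complete intersection. Let $I\subset S$ and $I_p\subset S_p$ be the ideals of $C$. Set $C_p:=C\cap(\Pi_p-L)$, a finite set.

Say that a pair of nonzero elements of $S$ \emph{fits at $p$} if their initial forms at $p$ have $C_p$ as their set of common zeros. For instance, a pair in $S_p$ fits if its residues modulo $\fm_p$ have $C_p$ as their set of common zeros. Indeed, if one residue is $0$, then the other is a nonzero constant and $C_p$ is empty, because $C_p$ is finite. If $C_p$ is nonempty, then both members of such a pair have order $0$.

We now make three choices, which remain fixed.

First, $S/I$ is the product of the function fields of the components of $C$. Take the coordinate $x_2$ general. Then $x_2$ vanishes at no point of $C\cap L$, and $z$ separates the geometric points of $\operatorname{Spec}(S/I)$ over $K$. Also, $dt$ or $dz$ is nonzero on each component, so each function field is separable over $K(z)$. Hence $z$ generates $S/I$ over $K$. Therefore
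\[
I=(\eta,F)\quad\text{with}\quad F\in K[z]\ \text{ and }\ \eta\in w+K[z].
\]
Fix a nonempty finite set of places $\Sigma_0$ such that, for $p\notin\Sigma_0$, the set $C_p$ is nonempty, the elements $\eta,F$ lie in $S_p$ and generate $I_p$, and the residue of $F$ modulo $\fm_p$ still has degree $\fd F$.

Second, the part of $C-L$ lying over the semilocal ring of $\Sigma_0$ is semilocal. So the determinant of its conormal sheaf has a generator $\theta$. Choose $\lambda\in K[z]$, prime to $F$, such that
\begin{equation}\label{lambda}
\lambda\,\eta\wedge F\in K^*\theta\quad\text{in }\textstyle\bigwedge^2(I/I^2).
\end{equation}
As $\Sigma_0$ is nonempty, we may multiply $\lambda$ by an element of $K^*$ so that $\lambda\in S_p$ for all $p\notin\Sigma_0$.

Third, $\lambda$ and $F$ generate the unit ideal of $S_p$ for almost all $p$. Change $x_0,x_1$ so that $\infty$ is such a place and $\infty\notin\Sigma_0$. This change multiplies $z$ and $w$ by an element of $K^*$, so it preserves the subring $K[z]$. Now $\eta$, $F$, and $\lambda$ have degree $0$. Moreover, the leading coefficient of $F$ in $z$ is a unit at each finite place outside $\Sigma_0$.
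\end{setup}

The hypothesis that $L$ meets the components of $C$ is used only in the following proposition.

\begin{proposition}\label{cone}
In the setup of \textnormal{(\ref{curve})}, let $\widetilde C$ be the normalization of $C$, and let $N_0>0$. Then there is an integer $n$ such that, for every large $e$, there is a $G\in k[t,z]$ with the following properties.
\begin{enumerate}
\item[\textnormal{(1)}] We have $\deg G=e$ and $\fd G\le n$, and $\ini_\infty G$ is constant.
\item[\textnormal{(2)}] If $p\in\Sigma_0$, then $\ord_p(G-1)\ge N_0$.
\item[\textnormal{(3)}] On $\widetilde C$, the function $G$ has at most $n$ zeros, counted with multiplicity, over the places outside $\Sigma_0$. In particular, $G$ is prime to $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widetilde C_i$ be the components of $\widetilde C$. Let $g_i$ be the genus of $\widetilde C_i$, and $n_i$ the degree of $t\colon\widetilde C_i\to\PP^1$. Set $D:=t^*(\infty)$. Choose a point $o_i\in\widetilde C_i$ mapping into $L$. Both $x_2/x_0$ and $x_2/x_1$ have poles at $o_i$. So $t(o_i)\in\Sigma_0$; indeed, at any other place, $F$ gives an equation of integral dependence over $\cO_p$ for one of these functions.

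Let $A$ be the image of $k[t,z]$ in $S/I$. Its total ring of fractions is $S/I$. Its normalization is the coordinate ring of the open set $W\subset\widetilde C$ where $t$ and $z$ are regular. Set $b:=\prod_{p\in\Sigma_0}(t-p)^{N_0}$. Using the conductor of $A$, choose an effective divisor $\Delta$ supported on $W$ such that $\Gamma(W,\cO(-\Delta))\subset bA$.

The bundle $t_*\cO_{\widetilde C}(-\Delta)$ is a direct sum of line bundles of degrees at most $0$. So, over $\PP^1-\{\infty\}$, it has a basis $\{\gamma_j\}$ such that, for every $l$, each element of $H^0(\cO(lD-\Delta))$ has the form $\sum a_j\gamma_j$ with $a_j\in k[t]$ of degree at most $l$. By the choice of $\Delta$, each $\gamma_j$ is the image of $bH_j$ for some $H_j\in k[t,z]$. Fix $c>\max_j\deg(bH_j)$.

For large $e$, set $\nu_i:=(e-c)n_i-\deg\Delta-2g_i$. The divisor $(e-c)D-\Delta-\sum\nu_io_i$ has degree at least $2g_i$ on $\widetilde C_i$, so its $H^1$ vanishes. Hence there is a $\gamma\in H^0(\cO((e-c)D-\Delta))$ such that $1+bt^{e-\deg b}+\gamma$ vanishes to order at least $\nu_i$ at each $o_i$. Write $\gamma=\sum a_j\gamma_j$ with $\deg a_j\le e-c$, and set
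\[
G:=1+bt^{e-\deg b}+\sum a_jbH_j.
\]
Then (2) holds, and (1) holds if $n\ge\max_j\fd H_j$. On $\widetilde C$, the polar divisor of $G$ is $eD$. So $G$ has $en_i$ zeros on $\widetilde C_i$, and at most $cn_i+\deg\Delta+2g_i$ of them differ from $o_i$. Thus (3) holds for an $n$ independent of $e$.
\end{proof}

\section{Self-linked curves}

\begin{definition}\label{def}
Let $C\subset\PP^3$ be a reduced curve, and $L$ a line not contained in $C$. Call $C$ \emph{self-linked away from $L$} by two surfaces $X_1$ and $X_2$ if they have no common component and if their intersection cycle is $2C+mL$ for some $m\ge0$.

Then, on $\PP^3-L$, the scheme residual to $C$ in $X_1\cap X_2$ has cycle $C$ and has no embedded points, so it is $C$ again. Thus $C-L$ is self-linked in $\PP^3-L$ in the sense of \cite[(3.1)]{FKL}.
\end{definition}

\begin{theorem}\label{main}
Let $C$ be a reduced curve in $\PP^3$ over an algebraically closed field. Let $L$ be a line that meets every irreducible component of $C$, and is coplanar with none. Assume that $C-L$ is locally a complete intersection. Then $C$ is self-linked away from $L$, by surfaces $X_1$ and $X_2$ with
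\[
X_1\cdot X_2=2C+mL\quad\text{and}\quad m>0.
\]
In particular, $C\cup L$ is a set-theoretic complete intersection.
\end{theorem}

\begin{proof}
Use the setup of (\ref{curve}). We are going to construct a pair in $S$ that fits at every place. The construction depends on a large integer $e$. The word ``bounded'' and the symbol $O(1)$ refer to bounds independent of $e$.

\step{Step 1. The places in $\Sigma_0$.}
The pair $\sigma_*:=(\lambda\eta-F,\,F)$ generates $I$, and its wedge is $\lambda\,\eta\wedge F$. Let $p\in\Sigma_0$. By Lemma (\ref{serre}), the ideal $I_p$ has a pair of generators with wedge $\theta$. By \eqref{lambda}, after the first generator is multiplied by an element of $K^*$, the pair has the same wedge as $\sigma_*$. So Lemma (\ref{koszul}) gives an $M_p\in\SL_2(S)$ such that $M_p\sigma_*$ fits at $p$.

For $G\in S$, put
\[
\sigma(G):=(\lambda G\eta-F,\ GF),
\]
so that $\sigma(1)=\sigma_*$. Fix $N_0$ so large that, for each $p\in\Sigma_0$, the members of $M\sigma(G)$ have the same orders and initial forms at $p$ as those of $M_p\sigma_*$ whenever
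\[
\ord_p(G-1)\ge N_0\quad\text{and}\quad\ord_p(M-M_p)\ge N_0.
\]
Nothing so far depends on $e$. Now take $n$ and $G$ from Proposition (\ref{cone}), and set
\[
(f,g):=\sigma(G).
\]
Then $f$ and $g$ have bounded fiber degree, and they lie in $S_p$ for all finite $p\notin\Sigma_0$. Moreover,
\begin{equation}\label{top}
\deg f=\deg g=e,\qquad \ini_\infty f=\ini_\infty(\lambda\eta),\qquad\ini_\infty g=\ini_\infty F.
\end{equation}

\step{Step 2. The places where $\lambda G$ meets $C$.}
Let $r\in K$ be the resultant in $z$ of $F$ and $\lambda G$, the latter being given the formal degree $n+\fd\lambda$. Then $r\ne0$, and
\[
r=\lambda GU+FV,
\]
where $U,V\in K[z]$ have bounded degree in $z$, and their coefficients are given by fixed integer polynomials in the coefficients of $F$ and $\lambda G$.

Let $p\notin\Sigma_0$ be finite. Then $r$, $U$, and $V$ lie in $S_p$. Up to a unit of $\cO_p$, the resultant $r$ is the norm of $\lambda G$ from $S/I$ to $K$. So $\ord_pr$ is the number of zeros of $\lambda G$ on $\widetilde C$ over $p$. By Proposition (\ref{cone})(3), the sum of these orders is at most some $n_1$ independent of $e$. Let $\Sigma_1$ be the set of finite $p\notin\Sigma_0$ with $\ord_pr>0$. Specializing the first assertion of Lemma (\ref{umbrella}), we find that
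\begin{equation}\label{gen}
f,g\ \text{ generate }I,\text{ and generate }I_p\text{ for all finite }p\notin\Sigma_0\cup\Sigma_1.
\end{equation}

In Lemma (\ref{umbrella}), fix $u'$, $h'$, and $M'$, and let $c$ be an exponent of $r$ that clears all their denominators. Set $N_1:=(2c+1)n_1+1$. Let $p\in\Sigma_1$, and let $G_p$ be the remainder of $G$ on division by $(t-p)^{N_1}$. Unlike $G$, the polynomial $G_p$ has bounded size. Form $r_p$, $U_p$, and $V_p$ from $G_p$ as above. They too have bounded size. Also $\ord_pr_p=\ord_pr\le n_1$, because $r_p\equiv r$ modulo $\fm_p^{N_1}$.

Specialize Lemma (\ref{umbrella}) to $\eta,F,\lambda,G_p,U_p,V_p$. We obtain $M_p\in\SL_2(S)$ and $u_p,h_p\in S$, all of bounded size and of order at least $-cn_1$ at $p$, such that
\begin{equation}\label{local}
M_p\,\sigma(G_p)=(f_p,u_p)\quad\text{and}\quad u_p^2-h_pf_p=\eta,
\quad\text{where } f_p:=\lambda^2G_p^4\eta-F^2.
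\end{equation}
The pair $(f_p,\eta)$ lies in $S_p$ and generates $(F^2,\eta)$. So it fits at $p$, and its members have order $0$.

\step{Step 3. Approximation.}
Set $\Sigma:=\Sigma_0\cup\Sigma_1\cup\{\infty\}$ and $M_\infty:=1$. Take a bounded $N$ greater than each of $N_0$, $cn_1$, and $\sum_{p\in\Sigma}\fd M_p$. Proposition (\ref{approx}) provides a matrix
\[
M=\begin{pmatrix}A&A'\\ B&B'\end{pmatrix}\in\SL_2(S)
\]
of bounded size. Set $(f_1,u):=M(f,g)$. Then $f_1,u$ generate $I$, and
\begin{equation}\label{cramer}
Au=g+Bf_1\quad\text{and}\quad A'u=-f+B'f_1.
\end{equation}
Let $\Sigma_2$ be the set of $p\notin\Sigma$ such that $M\notin\SL_2(S_p)$, and set $T:=\Sigma_0\cup\Sigma_1\cup\Sigma_2$. Then $\#T$ is bounded. At a finite place $p\notin T$, the pair $(f_1,u)$ generates $I_p$ by \eqref{gen}.

We claim that, \emph{for each $p\in T$, there is an $h_p\in S$ such that $(f_1,\,u^2-h_pf_1)$ fits at $p$; moreover, the orders of both members at $p$ are bounded, $\fd h_p$ is bounded, and $\ord_ph_p$ is bounded below.}

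If $p\in\Sigma_0$, then $h_p:=0$ works by the choice of $N_0$.

If $p\in\Sigma_1$, take the $h_p$ of \eqref{local}. The pair
\[
(f_1,u)-(f_p,u_p)=(M-M_p)\,\sigma(G)+M_p\bigl(\sigma(G)-\sigma(G_p)\bigr)
\]
has order at least $\min(N,\,N_1-cn_1)$ at $p$, and this number exceeds $cn_1$. Since $u_p$ and $h_p$ have order at least $-cn_1$, it follows that
\[
f_1\equiv f_p\quad\text{and}\quad u^2-h_pf_1\equiv\eta\pmod{\fm_pS_p}.
\]
Thus the claim holds at $p$.

Finally, let $p\in\Sigma_2$. By Proposition (\ref{approx})(2), there is a $\mu\in K^*$ of bounded size such that $(\mu A,\mu A')$ is congruent modulo $\fm_pS_p$ to $(1,\kappa)$ or to $(\kappa,1)$, with $\kappa\in k$. By \eqref{cramer}, the two cases are symmetric; take the first. Then $\mu f_1\equiv f+\kappa g$. Set $a:=1-\mu A\in\fm_pS_p$, and $E:=1+a+\dots+a^{j-1}$ for some $j\ge1$. Multiplying the first equation of \eqref{cramer} by $E$ gives
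\[
\mu^{-1}(u-\mu EBf_1)=Eg+a^j\mu^{-1}u.
\]
The order of $\mu^{-1}u$ at $p$ is bounded below. So, for a bounded $j$, the right side is congruent to $g$ modulo $\fm_pS_p$. Set $h_p:=\mu EB\,(2u-\mu EBf_1)$. Then
\[
\mu^{-2}(u^2-h_pf_1)=\mu^{-2}(u-\mu EBf_1)^2\equiv g^2.
\]
By \eqref{gen}, the residues of $f+\kappa g$ and $g^2$ have $C_p$ as their set of common zeros, and $C_p$ is nonempty. The claim is proved.

\step{Step 4. All the finite places at once.}
Take a bounded $N_2>0$ such that
\[
N_2+\ord_pf_1>\ord_p(u^2-h_pf_1)\quad\text{for all }p\in T.
\]
Apply the Chinese remainder theorem to each coefficient of the $h_p$, after clearing their poles on $T$. We obtain an $h\in S$ of bounded size such that $\ord_p(h-h_p)\ge N_2$ for $p\in T$, and $h\in S_p$ for all other finite $p$. Set
\[
g_1:=u^2-hf_1\quad\text{and}\quad\Theta:=\prod_{p\in T}(t-p)^{N_2}.
\]
Then, \emph{for any $Q\in R$, the pair $(f_1,\,g_1-\Theta Qf_1)$ fits at every finite place.} Indeed, at $p\in T$, it has the same initial forms as the pair in Step 3. At a finite $p\notin T$, it lies in $S_p$ and generates the ideal $(f_1,u^2)$.

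\step{Step 5. The place $\infty$.}
Since $\ord_\infty(M-1)\ge N$, we have $\deg(A-1)\le-N$ and $\deg A'\le-N$. So \eqref{top} yields
\begin{equation}\label{topf}
\deg f_1=e\quad\text{and}\quad\ini_\infty f_1=\ini_\infty(\lambda\eta).
\end{equation}
It remains to choose $Q$. By \eqref{cramer},
\[
A^2g_1=g^2+Hf_1\quad\text{where}\quad H:=B(Au+g)-A^2h.
\]
Now, $H=H_0+H_1G$, where $H_0$ and $H_1$ have bounded size. So there is a nonzero $d\in k[t]$ of bounded degree such that $dA^2$ and $dH$ lie in $R$.

Assign weight $1$ to $t$, and weight $2$ to $z$ and $w$. The weight of a nonzero element of $S$ is at most the sum of its degree and its fiber degree. Hence $dH$ has weight at most $e+O(1)$. Also, $A-1$ is zero or has negative weight, because $N>\fd M$. Therefore, with $l:=\deg(d\Theta)$, the polynomial $d\Theta A^2$ is a nonzero constant times $t^l$, plus terms of weight less than $l$. So we may divide by it in $k[z,w][t]$:
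\[
dH=d\Theta A^2\,Q+\rho\quad\text{with }Q,\rho\in R,
\]
where $\rho$ has degree less than $l$ in $t$. No step of the division raises the weight. So $\rho$ has weight at most $e+O(1)$, and therefore
\[
\deg\rho\le e/2+O(1).
\]

Set $g_2:=g_1-\Theta Qf_1$. Then
\[
A^2g_2=g^2+\rho f_1/d.
\]
On the right, the first term has degree $2e$, and the second has degree at most $3e/2+O(1)$. Hence, for large $e$,
\[
\ini_\infty g_2=(\ini_\infty F)^2.
\]
In $S_\infty$, the elements $\eta,F$ generate $I_\infty$, and $\lambda,F$ generate the unit ideal. So, by \eqref{topf}, the pair $(f_1,g_2)$ fits at $\infty$. By Step 4, it fits at every place.

\step{Step 6. The two surfaces.}
Multiply $f_1$ and $g_2$ by elements of $K^*$ so that both have order $0$ at every finite place. The results lie in $R$. Their homogenizations define surfaces $X_1$ and $X_2$, and restrict on each $\Pi_p-L$ to $\ini_pf_1$ and $\ini_pg_2$. Hence, as sets,
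\[
(X_1\cap X_2)-L=C-L.
\]
In particular, $X_1$ and $X_2$ have no common component. In $S$, we have $(f_1,g_2)=(f_1,u^2)$ and $(f_1,u)=I$. So the intersection multiplicity along each component of $C$ is $2$. Thus $X_1\cdot X_2=2C+mL$ with $m\ge0$.

Finally, the order of $f_1$ is $0$ at the finite places outside $T$, and is bounded on $T$. So
\[
\deg X_1=e-\sum_{p\in T}\ord_pf_1=e+O(1).
\]
By B\'ezout's theorem, $m=\deg X_1\deg X_2-2\deg C$, which is positive for large $e$.
\end{proof}

\begin{corollary}\label{cor}
Let $C\subset\PP^3$ be an integral curve, and $L\ne C$ a line such that $C-L$ is locally a complete intersection; for example, $C$ may be any smooth connected curve. Then the following conditions are equivalent:
\begin{enumerate}
\item[\textnormal{(1)}] $L$ meets $C$;
\item[\textnormal{(2)}] $2C+mL$ is the intersection cycle of two surfaces for some $m>0$;
\item[\textnormal{(3)}] $C\cup L$ is a set-theoretic complete intersection.
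\end{enumerate}
\end{corollary}

\begin{proof}
Assume (1). If $C$ and $L$ are not coplanar, then Theorem (\ref{main}) gives (2). If they are, then $2C+L$ is a plane curve, so (2) holds again. Plainly, (2) implies (3). Finally, (3) implies (1), because the intersection of two surfaces in $\PP^3$ is connected.
\end{proof}

\begin{example}\label{noline}
The line cannot be omitted. In characteristic $0$, let $C$ be a smooth elliptic quintic in $\PP^3$. Then $\omega_C\simeq\cO_C$. But $C$ is not a complete intersection, since its degree is prime and it lies in no plane. By \cite{BE} or \cite[Thm.~(3.2)]{FKL}, no two surfaces have intersection cycle $2C$. By Corollary (\ref{cor}), however, each line $L$ that meets $C$ occurs in an intersection cycle of the form $2C+mL$.

Whether some higher multiple of $C$ is, by itself, the intersection cycle of two surfaces is a question our method leaves untouched. The construction needs $e$ large, and then $m$ is large too.
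\end{example}

\begin{example}\label{notone}
The coefficient $2$ cannot be lowered. Assume $k$ uncountable. Let $C$ be a smooth connected curve of positive genus such that $\omega_C\not\simeq\cO_C(a)$ for every $a$; for instance, $C$ may be a quintic of genus $2$. Let $L$ be a line that meets $C$ at a single point $x$. Suppose that $C+mL$ is the intersection cycle of two surfaces, of degrees $m_1$ and $m_2$, and set $a:=m_1+m_2-4$.

Then $C-\{x\}$ is the scheme-theoretic intersection of the surfaces in $\PP^3-L$. By adjunction, $\omega_C(-a)$ is trivial on $C-\{x\}$. So $\omega_C(-a)\simeq\cO_C(jx)$, where $j$ is determined by $a$, and $j\ne0$ by hypothesis. Now, $C$ embeds in its Jacobian, on which multiplication by $j$ is a finite map. Hence, for each $a$, only finitely many points $x$ are possible. Thus, if $x$ lies outside a certain countable subset of $C$, then no cycle $C+mL$ is the intersection of two surfaces.
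\end{example}

\end{document}
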